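\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Hecke operators in the cusp and the large sieve]{Hecke operators in the cusp and the spectral large sieve for factorable coefficients}
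\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that cusp forms for ${\rm SL}_3(\Z)$ satisfy the ideal large sieve bound $T^5+N$ if the Dirichlet polynomial is a product of short factors, and we prove the analogous result on ${\rm SL}_n(\Z)$, for every $n$, in regular spectral windows of bounded size. As applications we obtain a large values estimate of the strength of the density hypothesis for all $\sigma>1/2$, and a density theorem for exceptions to the Ramanujan conjecture that goes well beyond Sarnak's hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The spectral large sieve}
A large sieve inequality measures how close the Hecke eigenvalues in a family of automorphic forms come to being an orthogonal system. Let $\pi$ run through the representations generated by Hecke-Maa{\ss} cusp forms for ${\rm SL}_n(\Z)$, with unitarily normalized Hecke eigenvalues $\lambda_\pi(m)$ and spectral parameter $\mu_\pi\in\mathfrak a^*_{\mathbb C}$. By \cite{Li} the harmonic weights satisfy
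\begin{equation}\label{weights}
\cN(\pi):=\operatorname{res}_{s=1}L(s,\pi\times\tilde\pi)\ll(1+\|\mu_\pi\|)^\eps.
\end{equation}
For a finite family $\cF$, the ideal inequality reads
\begin{equation}\label{ideal}
\sum_{\pi\in\cF}\frac1{\cN(\pi)}\Bigl|\sum_{m\leq N}a(m)\lambda_\pi(m)\Bigr|^2\ll(|\cF|+N)^{1+\eps}\|a\|_2^2.
\end{equation}
For $n=2$ this is known, even for spectral intervals of length one \cite{DI,Ju}. From now on let $n\geq3$, put
$$D=n(n-1)/2,$$
and fix a compact set $\Omega\subseteq i\mathfrak a^*$ that does not meet the walls of the Weyl chambers. There are about $T^{D+n-1}$ forms with $\|\mu_\pi\|\leq T$, and a unit ball in $T\Omega$ contains about $T^D$ of them.

For $n=3$ and $\mu_\pi\in T\Omega$, Blomer and Buttcane \cite{BB}, improving on work of Young \cite{Y1}, obtained the constant $T^5+T^2N$ from the Kuznetsov formula. They also showed that the Eisenstein series, which are part of this formula, attain the second term. Young \cite{Y2} separated the cusp forms by duality and obtained $T^5+T^2N^{2/3}+N$ for a unit ball, which is ideal for $N\geq T^6$. For general $n$, the duality method of Duke and Kowalski \cite{DK}, in the form due to Pascadi and Thorner \cite{PT}, is ideal for unit balls if $N\geq T^{2D}$, while the Kuznetsov formula handles sums that are much shorter than the size of the family (see e.g.\ \cite{B2,Ja}). None of these results gives \eqref{ideal} at the critical length $N\approx|\cF|$.

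In this paper we reach the critical length for Dirichlet polynomials that factor into short pieces, as they do whenever a short polynomial is raised to a high power. Let $k\in\N$, $T\geq 2$ and $1\leq L_1,\ldots,L_k\leq L\leq T$, and write
\begin{equation}\label{setup}
A_j(\pi)=\sum_{\ell\leq L_j}a_j(\ell)\lambda_\pi(\ell),\qquad \|a_j\|_2\leq1,\qquad N=L_1\cdots L_k,
\end{equation}
with otherwise arbitrary complex numbers $a_j(\ell)$.

\begin{theorem}\label{thm1}
For $n=3$ we have
$$\sum_{\|\mu_\pi\|\leq T}\frac{|A_1(\pi)\cdots A_k(\pi)|^2}{\cN(\pi)}\ll_{k,\eps}T^\eps\bigl(T^5+L^3N\bigr).$$
\end{theorem}

\begin{theorem}\label{thm2}
For any $n\geq3$ and any $\mu_0\in T\Omega$ we have
$$\sum_{\|\mu_\pi-\mu_0\|\leq1}\frac{|A_1(\pi)\cdots A_k(\pi)|^2}{\cN(\pi)}\ll_{\Omega,k,\eps}T^\eps\bigl(T^{D}+L^{D}N\bigr).$$
\end{theorem}

Since $k$ is arbitrary, $L$ can be as small a power of $T$ as we please, and then both bounds have the shape \eqref{ideal}. Covering $T\Omega$ by unit balls, we obtain from Theorem \ref{thm2} the constant $T^{D+n-1}+T^{n-1}L^DN$. It is observed in \cite{BB} that an inequality for the full spectrum and arbitrary coefficients cannot do better than $T^{D+n-1}+T^{D-1}N$. For small $L$, Theorem \ref{thm1} passes this barrier for $n=3$, and Theorem \ref{thm2} passes it for all $n\geq4$.

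Some hypothesis on the coefficients is needed even for cusp forms. This is a simple consequence of the functional equation, which we include to put the theorems in context.

\begin{prop}\label{lower}
Let $\cF$ be the family in Theorem \ref{thm2}. For large $T$ there is a non-zero sequence $a(m)$, $m\leq T^{n+\eps}$, for which the left hand side of \eqref{ideal} is $\gg T^{1-\eps}|\cF|\,\|a\|_2^2$.
\end{prop}

\subsection{Density theorems}
Let $\cF$ be the family in Theorem \ref{thm1} or in Theorem \ref{thm2}, and accordingly put $\mathcal V=T^5$ or $\mathcal V=T^D$.

\begin{cor}\label{cor1}
Let $\eta>0$, $T^\eta\leq L\leq T$, $1/2\leq\sigma\leq1$ and $\sum_{\ell\leq L}|a(\ell)|^2\leq L$. Then
$$\#\Bigl\{\pi\in\cF:\Bigl|\sum_{\ell\leq L}a(\ell)\lambda_\pi(\ell)\Bigr|\geq L^\sigma\Bigr\}\ll_{\eta,\eps}\mathcal V^{2(1-\sigma)+\eps}L^{(D+1)(2\sigma-1)}.$$
\end{cor}

For short polynomials this is the exponent of the density hypothesis, in the entire range of $\sigma$. Next let $\alpha_{\pi,1}(p),\ldots,\alpha_{\pi,n}(p)$ denote the Satake parameters at a prime $p$.

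\begin{cor}\label{cor2}
For a fixed prime $p$ and $0\leq\theta\leq1/2$ we have
$$\#\bigl\{\pi\in\cF:\max_i|\alpha_{\pi,i}(p)|\geq p^\theta\bigr\}\ll_{p,\eps}\mathcal V^{1-2\theta+\eps}.$$
In particular, $O(T^{D+n-1-n(n-1)\theta+\eps})$ such forms have $\mu_\pi\in T\Omega$.
\end{cor}

Sarnak's density hypothesis, established in the spectral aspect by Assing and Jana \cite{AJ}, asks for the saving $T^{(n+2)\theta}$. Away from the walls we save $T^{n(n-1)\theta}$, and for $n=3$ we save $T^{10\theta}$ in the whole spectrum. The method of Lichtman and Pascadi \cite{LP} gives $T^{D(1-2\theta)/(2\theta)+\eps}$ for a unit ball. This is non-trivial only for $\theta>1/4$, and Corollary \ref{cor2} improves it for all $0<\theta<1/2$.\\

Our proofs use no trace formula. The spectral sums in question are detected by the mass that a linear combination of cusp forms carries in the highest part of the cusp. We move this mass down by applying one factor $A_j$ at a time. A lattice in the cusp has a gap between two of its successive minima, which a Hecke operator of small index cannot close. The operator therefore splits into two parabolic pieces that act on Fourier coefficients like annihilation and creation operators, so that $A_j$ costs $\|a_j\|_2$ rather than $\|a_j\|_1$. The difficulty is that localizing a cusp form destroys its cuspidality and brings the Eisenstein spectrum back. For $n=3$ we bound the resulting constant terms directly. For general $n$ we show that they occur microlocally only if the short vectors are in special position, and then the diagonal flow carries the mass higher into the cusp, where it must eventually vanish.

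Several ingredients have antecedents. A geometric approach to the ${\rm GL}(n)$ large sieve was introduced by Venkatesh \cite{Ve}, and Stade's formula was applied to unit windows by Blomer \cite{B1}. Soundararajan \cite{So} used Hecke relations to control mass in the cusp. Our height function is modelled on that of Eskin, Margulis and Mozes \cite{EMM}, and the invariance of microlocal lifts under the diagonal flow is familiar from \cite{SV}. We do not obtain \eqref{ideal} for large balls when $n\geq4$, and the condition $L\leq T$ excludes the polynomials needed to detect zeros of $L$-functions.\\

We fix some \textbf{notation}. The value of $\eps$ may change from line to line, and $T$ is always sufficiently large. A quantity is \emph{negligible} if it is $O_K(T^{-K})$ for all $K$. For operators, $\equiv$ denotes equality up to an operator of negligible norm.

\section{Hecke operators in the cusp}

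\subsection{Lattices}
Let $G=\{g\in{\rm GL}_n(\R):|\det g|=1\}$, with Lie algebra $\mathfrak g$. We identify $X={\rm GL}_n(\Z)\backslash G$ with the space of unimodular lattices $\Lambda=\Z^ng$ of row vectors. We write $R(g)f(\Lambda)=f(\Lambda g)$ and $|\nabla f|^2=\sum_Y|Yf|^2$, where $Y$ runs over an orthonormal basis of $\mathfrak g$. The Hecke operators are
$$\cT_\ell f(\Lambda)=\ell^{-(n-1)/2}\sum_{[\Lambda':\Lambda]=\ell}f(\ell^{1/n}\Lambda').$$
The adjoint $\cT_\ell^*$ is the corresponding sum over sublattices, and passing to the dual lattice $\Lambda^*$ interchanges the two. Let $\varphi_\pi$ be the $L^2$-normalized Hecke-Maa{\ss} form in $\pi$, and let $\cH_\pi\subseteq L^2(X)$ be the closed span of its translates. On $\cH_\pi$ the operator $\cT_\ell$ acts by $\lambda_\pi(\ell)$ or by its conjugate, depending on conventions. As the $a_j$ may be conjugated, we can assume that
$$\cA_j=\sum_{\ell\leq L_j}a_j(\ell)\cT_\ell$$
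acts by $A_j(\pi)$. For $\|\mu_\pi\|\ll T$, the Cauchy-Schwarz inequality and \cite{Li} give
\begin{equation}\label{trivial}
|A_j(\pi)|^2\ll T^\eps L_j.
\end{equation}

Let $\nu_1\leq\ldots\leq\nu_n$ be the successive minima of $\Lambda$. If $\nu_r<\nu_{r+1}$, let $V_r(\Lambda)$ be the real span of the lattice vectors of length at most $\nu_r$. For a $\Lambda$-rational subspace $V$ of dimension $r$ let $d_\Lambda(V)$ be the covolume of $\Lambda\cap V$ in $V$. By the theorems of Minkowski and Mahler,
$$d_\Lambda(V)\gg\nu_1\cdots\nu_r,\qquad d_\Lambda(V_r(\Lambda))\asymp\nu_1\cdots\nu_r,\qquad\nu_i(\Lambda^*)\asymp\nu_{n+1-i}(\Lambda)^{-1}.$$
We define the height
$$H(\Lambda)=\min_{1\leq r\leq n}\bigl(\nu_1\cdots\nu_rZ^{r(n-r)}\bigr)^{n/r},\qquad Z=L^{1/2}\log T,$$
which is small in the cusp. If $[\Lambda':\Lambda]=\ell$, then $\nu_i(\Lambda)/\ell\leq\nu_i(\Lambda')\leq\nu_i(\Lambda)$. Thus
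\begin{equation}\label{height}
\nu_1^n\leq H\leq Z^{2D}\nu_1^n,\qquad H(\Lambda g)\leq\|g\|^nH(\Lambda),\qquad H(\ell^{1/n}\Lambda')\leq\ell H(\Lambda).
\end{equation}
Let $r=r(\Lambda)$ be the smallest index at which the minimum is attained. If $H<1$, then $r<n$. Now $H^{1/n}$ is the least geometric mean of an initial segment of the sequence $\nu_iZ^{n+1-2i}$, so it lies between the $r$-th and the $(r+1)$-st term. Therefore
\begin{equation}\label{gap}
\nu_{r+1}\geq Z^2\nu_r\qquad\text{if }H(\Lambda)<1\text{ and }r=r(\Lambda).
\end{equation}

\subsection{Fourier expansion}
Let $P$ be the stabilizer of $e_n=(0,\ldots,0,1)$. Then $\mathcal X=P(\Z)\backslash G$ is the space of pairs $(\Lambda,x)$ with $x=e_ng$ a primitive vector of $\Lambda$. For $1\leq j<n$ let $U_j$ be the group of upper triangular unipotent matrices whose upper left $j\times j$ block is the identity, and put $U=U_1$. For a function $u$ on $\mathcal X$ and $m=(m_j,\ldots,m_{n-1})$ let
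$$W_mu(g)=\int_{U_j(\Z)\backslash U_j(\R)}u(wg)\,e\Bigl(-\sum_{i\geq j}m_iw_{i,i+1}\Bigr)dw.$$
We call $m$ \emph{generic} if $m\in\N^{n-1}$, and \emph{degenerate of type $j$} if $m\in\{0\}\times\N^{n-1-j}$. Accordingly $|W_mu|$ is a function on $U(\R)\backslash G$ or on ${\rm GL}_j(\Z)U_j(\R)\backslash G$. For a weight $\Phi\geq0$ on $\R^n$ we denote by $\|\cdot\|_\Phi$ the $L^2$-norm with respect to $\Phi(e_ng)\,dg$ on any of these quotients or on $\mathcal X$, and we omit $\Phi$ if $\Phi=1$. Expanding along one column at a time, starting with the last, and unfolding the non-zero frequencies, we obtain Parseval's identity
\begin{equation}\label{parseval}
\|u\|_\Phi^2=\sum_{m\text{ generic}}\|W_mu\|_\Phi^2+\sum_{m\text{ degenerate}}\|W_mu\|_\Phi^2.
\end{equation}

The operator $\cT_\ell$ acts on functions on $\mathcal X$ if $x$ is replaced with the primitive vector of $\ell^{1/n}\Lambda'$ in the same direction. It preserves each type of Fourier coefficient. For $m\in\N_0^{n-1}$ we have the usual formula (cf.\ \cite[Theorem 9.3.11]{Go})
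\begin{equation}\label{pieri}
W_m\cT_\ell u(g)=\sum_{\substack{c_1\cdots c_n=\ell\\ c_{i+1}\mid m_i}}\prod_{i=1}^nc_i^{\frac{n+1}2-i}\;W_{m^c}u(\ell^{1/n}c^{-1}g),\qquad m_i^c=\frac{m_ic_i}{c_{i+1}},
\end{equation}
where $c=\diag(c_1,\ldots,c_n)$. Indeed, the superlattices are $\Z^nM^{-1}g$ with $M$ integral and upper triangular, with diagonal $c$ and $0\leq M_{ij}<c_i$ for $i<j$. After a change of variables, $M$ contributes $e(-\sum_im_iM_{i,i+1}/c_{i+1})W_{m^c}u(\ell^{1/n}c^{-1}g)$ if $m^c$ is integral, and zero otherwise. Summing over $M$ gives \eqref{pieri}. The product over $i$ is the square root of the modular character, so the term belonging to $c$ has norm $\|W_{m^c}u\|$.

Large indices can be discarded: if $\Phi$ is supported in $|x|\leq\varrho$, then
\begin{equation}\label{tail}
\sum_{\substack{m\text{ generic}\\ \max m_i>Q}}\|W_mu\|_\Phi^2\leq(\varrho^n/Q)^{2/D}\|\nabla u\|_\Phi^2.
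\end{equation}
To see this, write $g=w\diag(t_1,\ldots,t_n)\kappa$ with $w\in U(\R)$, $\kappa\in{\rm O}(n)$, and put $y_i=t_i/t_{i+1}$. Since $\prod_iy_i^i=|e_ng|^{-n}$, some $m_iy_i$ exceeds $(Q/\varrho^n)^{1/D}$. For $Y=\kappa^{-1}E_{i,i+1}\kappa$ we have $|W_mYu(g)|=2\pi m_iy_i|W_mu(g)|$, and \eqref{tail} follows from \eqref{parseval}.

\section{Proof of Theorem \ref{thm1}}

In this section $n=3$.

\begin{lemma}\label{rank2}
Let $f$ be a smooth cuspidal function on $X$ with $\|f\|+\|\nabla f\|\leq T^{O(1)}$, and let $\rho>0$. Let either $\cA=\cA_j$ and $\rho'=L_j^{1/3}\rho$, or $\cA=\cA_j^*$ and $\rho'=L_j^{2/3}\rho$. If $(\rho')^3\leq1/(8L)$, then
$$\int_{\nu_1\leq\rho,\ \nu_2\geq3L\nu_1}|\cA f|^2\ll T^\eps\int_{\nu_1\leq\rho'}|f|^2+T^{-1}.$$
\end{lemma}

\textbf{Proof.} Call the integral on the right $I$. For $(\Lambda,x)\in\mathcal X$ let $\omega(\Lambda,x)|x|$ be the first minimum of the projection of $\Lambda$ to $x^\perp$. Fix a smooth $\chi$ with values in $[0,1]$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$, and put
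$$u(\Lambda,x)=f(\Lambda)\,\chi(\omega(\Lambda,x))\,\one_{|x|\leq\rho'}.$$
If $\omega>1$, then $\pm x$ are the only shortest vectors, so $\|u\|^2\leq2I$. If $\Lambda$ occurs on the left hand side and $x$ is a shortest vector, then $\omega\geq2L$. All Hecke neighbours of $(\Lambda,x)$ that enter $\cA$ then have $\omega\geq2$ and a marked vector of length at most $\rho'$, so that $\cA f(\Lambda)=\cA u(\Lambda,x)$. It therefore suffices to bound $\|\cA u\|^2$. We treat the three types of Fourier coefficients separately.

The coefficient of type $2$ vanishes, because $f$ is cuspidal and $x$ and $\omega$ are invariant under $U_2(\R)$.

For the generic part we use \eqref{pieri}. For any $v\in L^2(\mathcal X)$ we have
$$\sum_{m\in\N^2}|\langle W_m\cA_ju,W_mv\rangle|\leq\sum_{b_1,b_2}\sum_{c_1,c_2,c_3}|a_j(c_1c_2c_3)|\,\|W_{(b_1c_1,b_2c_2)}u\|\,\|W_{(b_1c_2,b_2c_3)}v\|.$$
By the Cauchy-Schwarz inequality, first in $c_1,c_3$ and then in $b_1,b_2,c_2$, this is
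$$\ll L^\eps\Bigl(\sum_m\tau(m_1)\tau(m_2)\|W_mu\|^2\Bigr)^{1/2}\Bigl(\sum_m\tau(m_1)\tau(m_2)\|W_mv\|^2\Bigr)^{1/2}.$$
Hence $\cA_j$ and $\cA_j^*$ have norm $O(T^\eps)$ on functions whose Fourier coefficients are generic with indices at most $T^{O(1)}$. The larger indices are negligible by \eqref{tail}, applied to $f\cdot\chi(\omega)$ with $\Phi=\one_{|x|\leq\rho'}$ (note that $\log\omega$ is Lipschitz). So the generic part is admissible.

On the part of type $1$, formula \eqref{pieri} shows that $\cT_\ell$ has norm at most $\tau_3(\ell)$, so $\cA$ has norm $O(L^{1/2+\eps})$. It remains to prove
\begin{equation}\label{type1}
\sum_{m_2\geq1}\|W_{(0,m_2)}u\|^2\ll(\rho')^3I.
\end{equation}
Let $g=\diag(t_1,t_2,t_3)\kappa$ with $t_3\leq\rho'\leq1/2$, and put $g_\tau=(1+\tau E_{12})g$. Then
$$W_{(0,m_2)}u(g)=\int_0^1W_{(m_2)}f(g_\tau)\,\chi(\omega(g_\tau))\,d\tau,$$
and without the factor $\chi$ the integral is zero. The projected lattice has the basis $(t_1,\tau t_2)$, $(0,t_2)$. If $t_2\leq2t_3$, then $t_1\geq t_2$, so $\omega(g_\tau)$ is constant and the integral vanishes. Suppose that $t_2>2t_3$, and let $\beta\leq2$. If $\omega(g_\tau)\leq\beta$, then $b\tau$ is within $\beta t_3/t_2$ of an integer for some integer $1\leq b\leq\beta t_3/t_1$. The set of such $\tau$ has measure at most $2\beta^2t_3^2/(t_1t_2)=2\beta^2t_3^3$. Hence the integral of $\omega^{-3/2}$ over $\{\tau:\omega\leq2\}$ is $O(t_3^3)$. Replacing $\chi$ with $\chi-1$, we obtain
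$$|W_{(0,m_2)}u(g)|^2\ll(\rho')^3\int_0^1|W_{(m_2)}f(g_\tau)|^2\,\omega(g_\tau)^{3/2}\one_{\omega(g_\tau)\leq2}\,d\tau.$$
By Parseval's identity along $U_2$, the left hand side of \eqref{type1} is therefore
$$\ll(\rho')^3\int_X|f(\Lambda)|^2\sum_{\substack{x\text{ primitive},\ |x|\leq\rho'\\ \omega(\Lambda,x)\leq2}}\omega(\Lambda,x)^{3/2}\,d\Lambda.$$
At most two vectors in the inner sum are shorter than $\nu_2$. As $\nu_3\geq1$, all others lie in the plane $V_2(\Lambda)$, of covolume $d\leq\nu_2^2$, and they satisfy $\omega\leq d/|x|^2$. For $\varrho\geq\nu_2$ this plane contains $O(\varrho^2/d)$ lattice vectors of length at most $\varrho$. So the inner sum is $O(1)$, and it is empty unless $\nu_1\leq\rho'$. This proves \eqref{type1}. \hfill$\square$\\

Let $y<1$. By \eqref{gap}, the lattices with $H\leq y$ and $r(\Lambda)=1$ are covered by the first case of the lemma with $\rho=y^{1/3}Z^{-2}$. The duals of those with $r(\Lambda)=2$ are covered by the second case with $\rho\asymp y^{2/3}Z^{-2}$ (and conjugate coefficients). In both cases the condition on $\rho'$ holds, and we obtain
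$$\int_{H\leq y}|\cA_jf|^2\ll T^\eps\int_{H\leq CL_jy}|f|^2+T^{-1}$$
with an absolute constant $C$. Using \eqref{trivial} when $y\geq1$, we conclude by induction on $k$ that
\begin{equation}\label{mass3}
\int_{H\leq y}|\cA_1\cdots\cA_kf|^2\ll T^\eps(1+Ny)\|f\|^2
\end{equation}
for all $y>0$ and all smooth $f\in\bigoplus_{\|\mu_\pi\|\leq T}\cH_\pi$ with $\|\nabla f\|\leq T^{O(1)}\|f\|$.\\

We now choose $f$. Extend functions on $G$ to ${\rm GL}_3(\R)$ so that positive scalars act trivially. For a smooth vector $\psi\in\cH_\pi$ put $w_\psi(g)=W_{(1,1)}\psi(\diag(T^2,T,1)g)$. Rankin-Selberg theory \cite{JS} gives
\begin{equation}\label{norm}
\langle\psi,\psi'\rangle=c_0\frac{\cN(\pi)}T\int w_\psi(h)\overline{w_{\psi'}(h)}\,dh
\end{equation}
with an absolute constant $c_0>0$. Here $h$ runs over the upper left copy of ${\rm GL}_2(\R)$ modulo its upper unipotent subgroup. By the theory of the Kirillov model \cite[Proposition 5]{Jq}, the restriction of $w_\psi$ to ${\rm GL}_2(\R)$ can be any smooth function with the correct equivariance and compact support modulo that subgroup. Fix $0\neq\phi\in C_c^\infty(\R_{>0}^2)$, and choose $\psi_\pi\in\cH_\pi$ such that $w_\pi=w_{\psi_\pi}$ satisfies $w_\pi(\diag(t_1,t_2)\kappa)=\phi(t_1,t_2)$ for $\kappa\in{\rm O}(2)$. Then $\|\psi_\pi\|^2\asymp\cN(\pi)/T$. We claim that
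\begin{equation}\label{smooth}
\|\nabla\psi_\pi\|\ll T\|\psi_\pi\|\qquad\text{for }\|\mu_\pi\|\leq T.
\end{equation}

Let $\mathfrak p$ be the Lie algebra of matrices with vanishing last row. On ${\rm GL}_2(\R)$ the $i$-th order derivatives of $w_\pi$ along $\mathfrak p$ are $O(T^i)$, so only $E_{31}$ and $E_{32}$ require an argument. We use the central elements $z_2=\sum E_{ab}E_{ba}$ and $z_3=\sum E_{ab}E_{bc}E_{ca}$, whose eigenvalues are $O(T^2)$ and $O(T^3)$. Substituting $E_{33}=-E_{11}-E_{22}$, we have, modulo elements of the enveloping algebra of $\mathfrak p$ of degree at most $2$ and $3$ respectively,
\begin{align*}
z_2&=2E_{23}E_{32}+2E_{13}E_{31},\\
z_3&=3E_{12}E_{23}E_{31}+3E_{13}E_{32}E_{21}+E_{13}E_{31}h_1+E_{23}E_{32}h_2,
\end{align*}
where $h_1,h_2$ are polynomials of degree at most one in $E_{11},E_{22}$. If we apply these to $w=w_\psi$ and evaluate at the identity, then factors $E_{12}$ and $E_{23}$ on the left become $2\pi iT$, and a factor $E_{13}$ on the left becomes $0$. We solve the first equation for $E_{32}w(1)$. Using it also for $h_2w$, we then solve the second for $E_{31}w(1)$. This gives
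$$|E_{31}w(1)|+|E_{32}w(1)|\ll\sum_{i\leq3}T^{1-i}\max_{\mathcal D}|\mathcal Dw(1)|,$$
where $\mathcal D$ runs over monomials of degree $i$ in a basis of $\mathfrak p$. We apply this to the translates $R(h)\psi_\pi$. It shows that on ${\rm GL}_2(\R)$ the function $|\nabla w_\pi|$ is $O(T)$ and vanishes outside the support of $w_\pi$. Now \eqref{smooth} follows from \eqref{norm}.

For $z\in\R^2$ let $\bar n(z)=1+z_1E_{31}+z_2E_{32}$, and let $c>0$ be a small constant. By \eqref{norm} and \eqref{smooth}, the mean value $c_\pi$ of
$$\int w_\pi(h\bar n(z))\overline{w_\pi(h)}\,dh$$
over $|z|\leq c/T$ satisfies $|c_\pi|\asymp1$. The second factor of the integrand does not depend on $\pi$. Consider the matrices $w\diag(T^2,T,1)h\bar n(z)$ with $w\in U(\Z)\backslash U(\R)$, $h$ in the support of this factor and $|z|\leq c/T$. They lie in a Siegel set, so they cover their image $\Sigma\subseteq X$ with bounded multiplicity, and the measure is $\asymp T^{-4}dw\,dh\,dz$. Bessel's inequality in $w$ and the Cauchy-Schwarz inequality in $h,z$ give
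$$\int_\Sigma\Bigl|\sum_\pi\beta_\pi\psi_\pi\Bigr|^2\gg T^{-6}\Bigl|\sum_\pi\beta_\pi c_\pi\Bigr|^2$$
for all $\beta_\pi\in\mathbb C$. Let $S$ be the sum in Theorem \ref{thm1}, and put
$$f=\sum_{\|\mu_\pi\|\leq T}\overline{c_\pi A_1(\pi)\cdots A_k(\pi)}\,\cN(\pi)^{-1}\psi_\pi.$$
Then $\|f\|^2\asymp S/T$ and $\int_\Sigma|\cA_1\cdots\cA_kf|^2\gg T^{-6}S^2$.

Each lattice in $\Sigma$ contains a vector $t(z_1,z_2,1)$ with $t\asymp1/T$. With $g_0=\diag(T^{1/3},T^{1/3},T^{-2/3})$ we therefore have $\nu_1^3\ll T^{-5}$, and hence $H\ll Z^6T^{-5}$, on $\Sigma g_0$. Applying \eqref{mass3} to $R(g_0)^{-1}f$, we find
$$T^{-6}S^2\ll T^\eps(1+NL^3T^{-5})\,S/T,$$
and Theorem \ref{thm1} follows. \hfill$\square$

\section{Proof of Proposition \ref{lower}}

We may assume $\cF\neq\emptyset$. There is $\pi_0\in\cF$ such that $\gg T^{-\eps}|\cF|$ forms $\pi\in\cF$ have the same parity as $\pi_0$ and satisfy $\|\mu_\pi-\mu_{\pi_0}\|\leq(\log T)^{-2}$. We keep only these. Write $L(s,\pi)=\gamma_\pi(s)L(1-s,\tilde\pi)$, and fix a large constant $C$. For $|\Im s-CT|\leq T$ and $\Re s\ll1$, Stirling's formula gives $|\gamma_{\pi_0}(s)|\asymp T^{n(1/2-\Re s)}$ and $\gamma_\pi(s)/\gamma_{\pi_0}(s)=1+o(1)$. Put
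$$a(m)=\int_{2+i(C-1)T}^{2+i(C+1)T}\exp\Bigl(\frac{(s-iCT)^2}{T^{2-2\eps}}\Bigr)\frac{m^{-s}}{\gamma_{\pi_0}(s)}\,ds.$$
The contour can be moved horizontally with negligible error. Moving to the right shows that $m^2a(m)$ is negligible for $m>T^{n+\eps}$, so these terms may be dropped. For the other $m$, the second derivative test on $\Re s=1/2$ gives $a(m)\ll(T/m)^{1/2}$, so $\|a\|_2^2\ll T\log T$. In $\sum_ma(m)\lambda_\pi(m)$ we apply the functional equation and move so far to the left that $|L(1-s,\tilde\pi)-1|\leq1/2$. This shows that the sum is $\gg T^{1-\eps}$ in absolute value, and the claim follows from \eqref{weights}. \hfill$\square$

\section{Analytic preparation}

For the rest of the paper $n\geq3$ is arbitrary, and $\cH$ is the sum of the $\cH_\pi$ with $\|\mu_\pi-\mu_0\|\leq1$. The real diagonal matrix $\xi_0=\diag(\mu_0)/(iT)$ is bounded and has well-spaced entries. All estimates are uniform in $\xi_0$.

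For $q\in C_c^\infty(\mathfrak g)$ define $\check q$ by $q(\xi)=\int\check q(Y)e^{i\tr(\xi Y)}dY$, and put
$$\Op(q)=\int_{\mathfrak g}\check q(Y)\chi(T^{-1/2}Y)R(\exp(Y/T))\,dY,$$
where now $0\leq\chi\leq1$ is a fixed radial bump function equal to $1$ near $0$. This operator preserves $\cH$, commutes with the Hecke operators, and is self-adjoint for real $q$. It moves supports by $O(T^{-1/2})$, and $\|\nabla\Op(q)f\|\ll T\|f\|$. Its norm is at most $\|\check q\|_1$, a quantity that is invariant under affine changes of variables in $q$. We use the following standard facts of semiclassical calculus (see \cite[Parts I and II]{NV}) for symbols in a bounded subset of $C_c^\infty(\mathfrak g)$.
\begin{enumerate}
\item[(P1)] If $q'=1$ in a fixed neighbourhood of $\supp q$, then $\Op(q)\Op(q')\equiv\Op(q')\Op(q)\equiv\Op(q)$. If $q'=0$ in such a neighbourhood, both products are negligible.
\item[(P2)] For bounded $g$ we have $R(g)\Op(q)R(g)^{-1}\equiv\Op(g\cdot q)$, where $(g\cdot q)(\xi)=q(g^{-1}\xi g)$.
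\item[(P3)] If $\supp q$ has distance $\gg1$ from the conjugacy class of $\xi_0$, then $\Op(q)$ is negligible on $\cH$.
\end{enumerate}
The last statement is ellipticity for the centre of the enveloping algebra. (With the opposite sign convention for $\mu_\pi$ one replaces $\xi_0$ with $-\xi_0$.)

\begin{lemma}\label{nonstat}
Let $\mathcal C$ be a fixed closed cone in $\R^n\setminus\{0\}$ whose elements are cyclic vectors for every $\xi\in\supp q$. If $m$ is degenerate and $e_ng\in\mathcal C$, then for every $K$ and every $u$ we have
$$|\Op(q)W_mu(g)|^2\ll_KT^{-K}\int_{\|b-1\|\leq1/2}|W_mu(gb)|^2\,db.$$
\end{lemma}

\textbf{Proof.} Let $m$ be of type $j$, let $V$ be the span of the last $n-j$ rows of $g$, and let $\mathfrak n_V=\{Y:\R^nY\subseteq V,\ VY=0\}$. The function $b\mapsto W_mu(gb)$ is left invariant under $\exp\mathfrak n_V$. The functional $\tr(\xi\,\cdot)$ vanishes on $\mathfrak n_V$ only if $V\xi\subseteq V$, which is impossible for $\xi\in\supp q$ as $V$ contains a cyclic vector. By compactness its norm on $\mathfrak n_V$ is $\gg1$. We write the kernel of $\Op(q)$ as an integral over $\xi$ with phase $-T\tr(\xi\log b)$, and use the coordinates $b=\exp(Y')\exp(Y'')$ with $Y'\in\mathfrak n_V$, $Y''\perp\mathfrak n_V$. Each integration by parts in $Y'$ saves $T^{1/2}$, and the lemma follows. \hfill$\square$\\

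We fix a radial symbol $q_0$ that equals $1$ on a large ball containing $\xi_0$ in its interior. Then $\Op(q_0)$ commutes with ${\rm O}(n)$, so it has $\varphi_\pi$ as an eigenfunction. Since $\|\nabla\varphi_\pi\|\ll T$, the eigenvalue is $1+O(\int|\check q_0(Y)|\,\|Y\|\,dY)+o(1)$. After dilating $q_0$ we can therefore assume
\begin{equation}\label{spherical}
\Op(q_0)\varphi_\pi=\vartheta_\pi\varphi_\pi,\qquad|\vartheta_\pi|\geq1/2.
\end{equation}
Let $\cB$ denote a product of some of the $\cA_j$; its norm is at most $T^{O(1)}$. Our main object is the operator norm
$$M(y,\cB)=\bigl\|\one_{H\leq y}\Op(q_0)\cB\bigr\|_{\cH\to L^2(X)},$$
which is non-decreasing in $y$. Operator norms below are taken between the same spaces.

\begin{lemma}\label{cells}
There is a constant $C_0\geq1$, depending only on $\Omega$ and $q_0$, such that for every fixed symbol $q$ equal to $1$ near $\xi_0$ we have
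$$M(y,\cB)\leq C_0\bigl\|\one_{H\leq C_0y}\Op(q)\cB\bigr\|+O_q(T^{-1}).$$
\end{lemma}

\textbf{Proof.} Take a partition of unity $\sum b_i=1$ by lattice translates of a fixed real bump function, rescaled to a small size $\eta$, and similarly rescaled functions $\tilde b_i$ equal to $1$ near $\supp b_i$. Each support is close to only $O(1)$ others. By (P1), for large $T$,
\begin{equation}\label{cotlar}
\Bigl\|\sum_i\Op(\tilde b_i)F_i\Bigr\|^2\ll\sum_i\|F_i\|^2,\qquad\sum_i\|\Op(q_0b_i)f\|^2\ll\|f\|^2,
\end{equation}
where $i$ is restricted by $q_0b_i\neq0$ and the constants do not depend on $\eta$. By (P3) we need only those $i$ for which $\supp\tilde b_i$ contains a conjugate $g_i\xi_0g_i^{-1}$. Since $\xi_0$ is regular, the $g_i$ can be chosen in a compact set independent of $\eta$. If $\eta$ is small in terms of $q$, then $g_i\cdot q=1$ near $\supp\tilde b_i$, and
$$\Op(q_0b_i)\equiv\Op(\tilde b_i)R(g_i)\Op(q)R(g_i)^{-1}\Op(q_0b_i).$$
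Hence for $f\in\cH$ the function $\Op(q_0)\cB f$ agrees on $\{H\leq y\}$, up to a negligible error, with $\sum_i\Op(\tilde b_i)F_i$, where
$$F_i=R(g_i)\,\one_{H\leq C_0y}\Op(q)\cB\,R(g_i)^{-1}\Op(q_0b_i)f.$$
The lemma now follows from \eqref{cotlar}. \hfill$\square$

\begin{lemma}\label{farcusp}
We have $M(y,\cB)\ll Ty^{1/n^2}\|\cB\|$.
\end{lemma}

\textbf{Proof.} We can assume that $y$ is small. If $H\leq y$, then $\nu_{r+1}/\nu_r\geq y^{-1/n^2}$ for some $r$. With $V=V_r(\Lambda)$, the orbit $\Lambda\exp\mathfrak n_V$ is a flat torus of diameter $O(\nu_r/\nu_{r+1})$, on which cuspidal functions have mean zero. For each $r$ these tori foliate their union. Poincar\'e's inequality gives $\|\one_{H\leq y}F\|\ll y^{1/n^2}\|\nabla F\|$ for cuspidal $F$, and we take $F=\Op(q_0)\cB f$. \hfill$\square$

\section{The cusp in arbitrary rank}

\subsection{Parabolic Hecke operators}
Let $X_r$ be the space of pairs $(\Lambda,V)$ with $V$ a $\Lambda$-rational subspace of dimension $r$. On functions on $X_r$ we let $\cT_\ell$ act with $V$ fixed. We define $\cT_\ell^+$ by keeping only the superlattices with $\Lambda'\cap V=\Lambda\cap V$, and $\cT_\ell^-$ by keeping only those with $\Lambda'\subseteq\Lambda+V$. Inserting the intermediate lattice $\Lambda+(\Lambda'\cap V)$, we see that
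\begin{equation}\label{factor}
\cT_\ell=\sum_{\ell_1\ell_2=\ell}\cT^-_{\ell_2}\cT^+_{\ell_1}.
\end{equation}
The map $(\Lambda,V)\mapsto(\Lambda^*,V^\perp)$ from $X_r$ to $X_{n-r}$ transforms $(\cT_\ell^-)^*$ into $\cT_\ell^+$, and it transforms the symbol $q(\xi)$ into $q(-\xi^\top)$. A function on $X$ that is supported where $\nu_r<\nu_{r+1}$ will be viewed as a function on $X_r$ supported where $V=V_r(\Lambda)$.

We call $V$ \emph{$\delta$-transversal} if the orthogonal projections of each standard basis vector $e_i$ to $V$ and to $V^\perp$ have length at least $\delta$. We call $\Lambda$ \emph{$(r,\delta)$-admissible} if $\nu_1\geq T^{-1/\delta}$, $\nu_{r+1}\geq\nu_r\log T$ and $V_r(\Lambda)$ is $\delta$-transversal.

\begin{lemma}\label{fock}
Fix $\delta>0$, and let $q$ be supported in a neighbourhood of $\xi_0$ or of $-\xi_0$ that is sufficiently small in terms of $\delta$ and $\Omega$. If $u_0\in L^2(X)$ is supported on $(r,\delta)$-admissible lattices and $u=\Op(q)u_0$, then
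$$\sum_{\ell\leq L}\|\cT_\ell^+u\|^2\ll T^\eps\|u_0\|^2.$$
\end{lemma}

\textbf{Proof.} After splitting $u_0$ into $O(\log^2T)$ pieces we may assume that on the support of $u$ we have $\nu_r\asymp\rho$ and $d\leq d_\Lambda(V_r(\Lambda))\leq3d/2$ for certain $\rho,d$. Put
$$\varrho=\rho(\log T)^{1/2},\qquad\mathcal C=\{x\neq0:|x_i|\geq\delta'|x|\text{ for all }i\},\qquad\Phi(x)=\lfloor\varrho/|x|\rfloor\,\one_{\mathcal C}(x).$$
If $\delta'$ is small in terms of $\delta$, then for every $\delta/2$-transversal $V$ the set $\{x\in V\cap\mathcal C:|x|\leq\varrho\}$ contains an $r$-dimensional ball of radius $\gg\varrho$. Since $\nu_r=o(\varrho)$ and $\varrho<\nu_{r+1}$, we have
\begin{equation}\label{count}
\sum_{x\in\Lambda\text{ primitive}}\Phi(x)=\#\{x\in\Lambda\cap\mathcal C:|x|\leq\varrho\}\asymp\Theta:=\varrho^r/d
\end{equation}
on the support of $u$. The elements of $\mathcal C$ are cyclic for $\pm\xi_0$, hence for all $\xi\in\supp q$.

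Let $\cT_\ell^\flat$ be the part of $\cT_\ell$ on $\mathcal X$ given by the superlattices in which $x$ stays primitive. Its Fourier coefficients are the terms with $c_n=1$ in \eqref{pieri}. Put $\Phi_\ell(x)=\Phi(\ell^{1/n}x)$. We claim that
\begin{equation}\label{compare}
\Theta\,\|\cT_\ell^+u\|^2\ll\|\cT_\ell^\flat u\|_{\Phi_\ell}^2.
\end{equation}
Suppose that $\cT_\ell^+u(\Lambda,V)\neq0$. Then $\ell^{1/n}\Lambda$ is contained in some $\Lambda_1\in\supp u$ with $V_r(\Lambda_1)=V$, and the two lattices have the same intersection with $V$. So they have the same vectors of length at most $\varrho$. In particular, $\Lambda$ determines $V$, and $\sum_x\Phi_\ell(x)\asymp\Theta$, where $x$ runs over the primitive vectors of $\Lambda$. Any other $\Lambda_2\in\supp u$ containing $\ell^{1/n}\Lambda$ has $V_r(\Lambda_2)=V$, and the index of $\Lambda_1\cap V$ in $\Lambda_2\cap V$ is at most $3/2$, hence equal to $1$. Thus $\cT_\ell^\flat u(\Lambda,x)=\cT_\ell^+u(\Lambda,V)$ whenever $\Phi_\ell(x)\neq0$, which proves \eqref{compare}.

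We expand the right hand side of \eqref{compare} by \eqref{parseval}. As $\Op(q)$ commutes with $W_m$ and $\cT_\ell^\flat$, Lemma \ref{nonstat} bounds the degenerate terms by
$$\ll_KT^{-K}\sup_{\|b-1\|\leq1/2}\|R(b)\cT_\ell^\flat u_0\|^2_{\Phi_\ell}\ll T^{O(1)-K}\|u_0\|^2.$$
By \eqref{pieri} the generic terms satisfy
$$\|W_m\cT_\ell^\flat u\|_{\Phi_\ell}^2\leq\tau_n(\ell)\sum_{\substack{c_1\cdots c_{n}=\ell,\ c_n=1\\ c_{i+1}\mid m_i}}\|W_{m^c}u\|_\Phi^2.$$
Since $c_i\mid m_i^c$, a given index $m'$ arises as $m^c$ from at most $\tau(m_1')\cdots\tau(m'_{n-1})$ triples $(\ell,m,c)$, and trivially from at most $L^n$. Using \eqref{tail} with $Q$ a large power of $T$, and then \eqref{count}, we obtain
$$\sum_{\ell\leq L}\sum_{m\text{ generic}}\|W_m\cT_\ell^\flat u\|_{\Phi_\ell}^2\ll T^\eps\|u\|_\Phi^2+T^{-2}\|\nabla u\|_\Phi^2\ll T^\eps\Theta\|u_0\|^2.$$
As $\Theta\gg1$, this proves the lemma. \hfill$\square$

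\subsection{The recursion}
The essential feature of the next lemma is that $C_1$ does not depend on $t$.

\begin{lemma}\label{recursion}
There is a constant $C_1\geq1$, depending only on $\Omega$ and $q_0$, such that for all fixed $t,K\geq2$ and all $T^{-K}\leq y<1/C_0$ we have
$$M(y,\cA_j\cB)\leq C_1M(y/t,\cA_j\cB)+O_{t,K,\eps}\bigl(T^\eps M(2C_0L_jy,\cB)+T^{-1}\bigr).$$
\end{lemma}

\textbf{Proof.} Let $g_i$ be the diagonal matrix with $i$-th entry $s^{1-n}$ and all other entries $s$, where $s$ is large in terms of $t$. Put $\mathcal G=\{1,g_1^{\pm1},\ldots,g_n^{\pm1}\}$. Let $V$ have dimension $1\leq r<n$. If $e_i\in V$, then $g_i$ multiplies volumes in $V$ by $s^{r-n}$, and if $e_i\perp V$, then $g_i^{-1}$ multiplies them by $s^{-r}$. By compactness there is $\delta>0$ such that for every $V$ that is not $\delta$-transversal, some $g\in\mathcal G$ multiplies volumes in $V$ by at most $2/s$. We also take $\delta\leq1/(K+n^2)$. Let
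$$E=\{\Lambda:H(\Lambda g)\leq y/(2t)\text{ for some }g\in\mathcal G\}.$$
Suppose that $H(\Lambda)\leq C_0y$, and put $r=r(\Lambda)$, $V=V_r(\Lambda)$. If $V$ is not $\delta$-transversal, then for a suitable $g\in\mathcal G$ we have
$$H(\Lambda g)\ll\bigl(d_{\Lambda g}(Vg)Z^{r(n-r)}\bigr)^{n/r}\ll s^{-1}H(\Lambda),$$
so that $\Lambda\in E$. Hence $\{H\leq C_0y\}\setminus E$ is the union of sets $E_1,\ldots,E_{n-1}$ such that on $E_r$ we have $H>y/(2t)$, the inequality \eqref{gap} holds, and $V_r$ is $\delta$-transversal.

Let $q,\tilde q$ be rescaled copies of fixed real bump functions centred at $\xi_0$, with $q=1$ near $\xi_0$ and $\tilde q=1$ near $\supp q$. We take the supports so small that Lemma \ref{fock} applies with $\delta/2$, and that $q_0=1$ near $\supp(g\cdot\tilde q)$ for all $g\in\mathcal G$. This is possible because $\mathcal G$ commutes with $\xi_0$. By Lemma \ref{cells} it suffices to estimate $\Op(q)\cA_j\cB$ on $E$ and on each $E_r$.

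For $g\in\mathcal G$ we have, by (P1) and (P2),
$$R(g)^{-1}\Op(q)\cA_j\cB\equiv\Op(g^{-1}\cdot q)\Op(q_0)\cA_j\cB\,R(g)^{-1},$$
and $R(g)^{-1}$ is unitary on $\cH$. Therefore
$$\|\one_E\Op(q)\cA_j\cB\|\leq(2n+1)\|\check q\|_1\,M(y/t,\cA_j\cB)+O(T^{-1}),$$
and $\|\check q\|_1$ does not depend on the scale of $q$.

Now let $f\in\cH$ and $v_0\in L^2(E_r)$ be unit vectors, and put $v=\Op(q)v_0$. Up to a negligible error,
$$\langle\Op(q)\cA_j\cB f,v_0\rangle=\langle\cA_j\Op(\tilde q)\Op(q_0)\cB f,v\rangle.$$
If $\Lambda\in\supp v$ and $[\Lambda':\Lambda]\leq L_j$, then $\nu_{r+1}(\Lambda')\gg\nu_r(\Lambda)\log^2T$ by \eqref{gap}, and so $V_r(\Lambda')=V_r(\Lambda)$. Together with \eqref{height} this shows that the inner product involves $\Op(q_0)\cB f$ only on $(r,\delta/2)$-admissible lattices with $H\leq2C_0L_jy$. Let $u_0$ be its restriction to these lattices, and put $u=\Op(\tilde q)u_0$. Then $\|u_0\|\leq M(2C_0L_jy,\cB)$. We may compute $\langle\cA_ju,v\rangle$ on $X_r$, and \eqref{factor} gives
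\begin{align*}
|\langle\cA_ju,v\rangle|&=\Bigl|\sum_{\ell_1\ell_2\leq L_j}a_j(\ell_1\ell_2)\langle\cT^+_{\ell_1}u,(\cT^-_{\ell_2})^*v\rangle\Bigr|\\
&\ll L^\eps\Bigl(\sum_{\ell\leq L}\|\cT_\ell^+u\|^2\Bigr)^{1/2}\Bigl(\sum_{\ell\leq L}\|(\cT_\ell^-)^*v\|^2\Bigr)^{1/2}.
\end{align*}
Lemma \ref{fock} applies to the first sum. It also applies to the second, since the duals of the lattices in $E_r$ are $(n-r,\delta/2)$-admissible. The result is $O(T^\eps\|u_0\|)$, as required. \hfill$\square$

\begin{prop}\label{mass}
For all $y>0$ we have $M(y,\cA_1\cdots\cA_k)^2\ll T^\eps(1+Ny)$.
\end{prop}

\textbf{Proof.} We use induction on $k$, the empty product being trivial. For $y\geq1/C_0$ the claim follows from \eqref{trivial}. Otherwise put $\cB=\cA_2\cdots\cA_k$. By Lemma \ref{farcusp} we can fix $K$ with $M(T^{-K},\cA_1\cB)\leq1$. Then we fix $t$ so large that $K\log C_1\leq\eps\log t$. At most $1+K\log T/\log t$ applications of Lemma \ref{recursion} bring $y$ below $T^{-K}$, and the accumulated powers of $C_1$ are $O(T^\eps)$. Hence
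$$M(y,\cA_1\cB)\ll T^\eps\bigl(1+M(2C_0L_1y,\cB)\bigr),$$
and the induction hypothesis completes the proof. \hfill$\square$

\section{The large sieve in a unit window}

We now prove Theorem \ref{thm2}. By unitarity $\{\mu_{\pi,i}\}=\{-\overline{\mu_{\pi,i}}\}$, so all parameters in the window are purely imaginary. We restrict to forms of one parity, and call the corresponding part of the sum $S$. For real $s\geq3$ let
$$E(\Lambda,s)=\sum_{0\neq x\in\Lambda}|x|^{-ns}\asymp_s\nu_1^{-ns}.$$
If the phases of the $\varphi_\pi$ are suitably chosen, then the Rankin-Selberg integral \cite[Theorem 12.1.4]{Go} and Stade's formula \cite{St} give
\begin{equation}\label{RS}
\int_X\varphi_\pi\overline{\varphi_{\pi'}}\,E(\cdot,s)=c(s)\frac{L(s,\pi\times\tilde\pi')}{(\cN(\pi)\cN(\pi'))^{1/2}}\,\mathcal K_s(\mu_\pi,\mu_{\pi'})
\end{equation}
with $c(s)>0$ and
$$\mathcal K_s(\mu,\mu')=\frac{\prod_{i,j}\Gamma_\R(s+\mu_i-\mu'_j)}{\bigl(\prod_{i,j}\Gamma_\R(1+\mu_i-\mu_j)\Gamma_\R(1+\mu_i'-\mu_j')\bigr)^{1/2}},\qquad\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2).$$
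By Stirling's formula, $|\mathcal K_s(\mu,\mu')|\asymp_sT^{D(s-1)}$ for $\mu,\mu'$ within distance $1$ of $\mu_0$. The kernel $\mathcal K_s$ is positive semi-definite, being a weighted inner product of Whittaker functions. So is $L(s,\pi\times\tilde\pi')-1$, by its Dirichlet series. Moreover $L(s,\pi\times\tilde\pi')\ll1$.

Let $\eps$ be small, and fix $s=(k+D+3)/\eps$. Put $\cB=\cA_1\cdots\cA_k$, with eigenvalues $B(\pi)$, and assume $S>0$. Choose $b_\pi$ with
$$|b_\pi|^2=\frac{|B(\pi)|^2}{S\,\cN(\pi)},\qquad b_\pi B(\pi)\mathcal K_s(\mu_\pi,\mu_0)\geq0,$$
so that $\sum|b_\pi|^2=1$. Let
$$f=\cB\sum_\pi b_\pi\varphi_\pi,\qquad I(s)=\int_X|f|^2\nu_1^{-ns}.$$
In \eqref{RS} we use positivity to replace the $L$-function with $1$, and then we apply the Cauchy-Schwarz inequality for the kernel $\mathcal K_s$. This gives
$$I(s)\gg\frac1{\mathcal K_s(\mu_0,\mu_0)}\Bigl|\sum_\pi\frac{b_\pi B(\pi)}{\cN(\pi)^{1/2}}\mathcal K_s(\mu_\pi,\mu_0)\Bigr|^2\gg T^{D(s-1)}S.$$
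On the other hand, estimating \eqref{RS} trivially gives $I(s+1)\ll T^{Ds}S$.

The region $\nu_1^n<T^{-D-\eps/s}$ contributes at most $T^{-D-\eps/s}I(s+1)=o(I(s))$ to $I(s)$. The region $\nu_1^n>T^{-D+\eps}$ contributes at most $T^{Ds-\eps s}\|f\|^2\ll T^{D(s-1)}$, by \eqref{trivial}. In the remaining region $\nu_1^{-ns}\leq T^{Ds+\eps}$. Hence
$$S\ll1+T^{D+\eps}\int_{\nu_1^n\leq T^{-D+\eps}}|f|^2.$$
By \eqref{spherical} we have $f=\Op(q_0)\cB f_0$ with $f_0\in\cH$ and $\|f_0\|\leq2$. By \eqref{height} and Proposition \ref{mass} we conclude that
$$S\ll1+T^{D+\eps}M(Z^{2D}T^{-D+\eps},\cB)^2\ll T^\eps(T^D+L^DN).$$
This proves Theorem \ref{thm2}. \hfill$\square$\\

For Corollary \ref{cor1}, let $k\geq0$ be the largest integer with $L^{k+D}\leq\mathcal V$; it is bounded in terms of $\eta$. We apply Theorem \ref{thm1} or Theorem \ref{thm2} with $k$ factors $a_j=L^{-1/2}a$, or with the single factor $A_1=1$ if $k=0$. By \eqref{weights} the number of forms in question is $O(T^\eps\mathcal VL^{-k(2\sigma-1)})$, and $L^k\geq\mathcal VL^{-D-1}$. \hfill$\square$\\

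For Corollary \ref{cor2}, let $\alpha_1$ be a Satake parameter of maximal modulus. Comparing coefficients in
$$\prod_{i=2}^n(1-\alpha_iz)\sum_{h\geq0}\lambda_\pi(p^h)z^h=(1-\alpha_1z)^{-1},$$
we see that for every $h\geq n$ there is $0\leq i<n$ with $|\lambda_\pi(p^{h-i})|\geq2^{1-n}|\alpha_1|^{h-i}$. Fix a small $\eta>0$ and choose $h$ with $p^h\asymp_pT^\eta$. If $\theta\geq\eta$, we apply Corollary \ref{cor1}, for each $i$, with $L=p^{h-i}$, $a=L^{1/2}\one_{\{L\}}$ and $\sigma=1/2+\theta-\eta$. This gives the bound $\mathcal V^{1-2\theta+O(\eta)}$. If $\theta<\eta$, the same bound follows from $|\cF|\ll T^\eps\mathcal V$, which is the case $A_1=1$ of the theorems. Letting $\eta$ tend to zero and covering $T\Omega$ by $O(T^{n-1})$ unit balls, we obtain both assertions. \hfill$\square$

\end{document}
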